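\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newenvironment{pf}[1][Proof]{\noindent\textbf{#1:} }{\hfill$\Box$\bigskip}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}

\begin{document}

\begin{center}
{\large\textbf{The isomorphism problem for Artin groups of FC type,\\ and a reduction of the general case to the Charney--Davis conjecture.}}
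\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the isomorphism problem for Artin groups of FC type. Two such groups are isomorphic if and only if their defining graphs are related by diagram twists and by a second explicit move, called a slide, and this can be decided algorithmically. The same holds in a larger class, which contains every Artin group of dimension at most $3$ with no parabolic subgroup of type $H_3$.

We also prove that the same classification holds for \emph{all} Artin groups if the conjecture of Charney and Davis that spherical Deligne complexes are CAT(1) is true. We do not prove that conjecture.
\end{abstract}

\tableofcontents

\section{Introduction.}

Consider a finite simplicial graph $\Gamma$ with vertex set $S$, whose edges carry labels $m_{st}\geq 2$. We put $m_{st}=\infty$ for non-adjacent vertices. The \textbf{Artin group} of $\Gamma$ is
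$$A_\Gamma=\langle\, S \mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}} \text{ whenever } m_{st}<\infty\,\rangle,$$
and the \textbf{Coxeter group} $W_\Gamma$ is its quotient by the squares of the generators. A subset $T\subseteq S$ is \textbf{spherical} if it generates a finite subgroup of $W_\Gamma$, and \textbf{irreducible} if it is not the union of two disjoint non-empty subsets that commute. The group is of \textbf{FC type} if every clique of $\Gamma$ is spherical. Its \textbf{dimension} is the largest size of a spherical subset.

The \textbf{isomorphism problem} asks when two graphs define the same Artin group (\cite{Cha16}). Brady, McCammond, M\"uhlherr and Neumann showed that diagram twists preserve the group (\cite{BMMN}). The problem has been solved for right-angled groups (\cite{Bau,Dro}), among spherical groups (\cite{Par04}), and among affine groups (\cite{HNRSV}). Vaskou solved it for large-type groups (\cite{Vas}, completed in \cite{MV}), by recognising their dihedral parabolic subgroups and then passing to the Coxeter quotient, where \cite{MW} applies. There are partial results for even groups (\cite{BGP}), and a reduction of the twist conjecture to graphs without separating vertices (\cite{JMS}).

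Two recent theorems make a general approach possible. Fioravanti proved the twist conjecture for Coxeter groups (\cite{Fio}), and OpenAI proved that intersections of parabolic subgroups of Artin groups are parabolic (\cite{OAIb}). The remaining difficulty is that an abstract isomorphism need not preserve standard generators, parabolic subgroups, or the kernel of the map to the Coxeter group.

\subsection{Main results.}

For a spherical $T$, the \textbf{spherical Deligne complex} $\mathcal S_T$ is the simplicial complex of cosets of the subgroups $\langle T\setminus t\rangle$ in $\langle T\rangle\leq A_\Gamma$. Its chambers are given the shape of the spherical simplex with dihedral angles $\pi/m_{st}$. Charney and Davis conjectured that $\mathcal S_T$ is always CAT(1), which amounts to the Moussong metric on every Deligne complex being CAT(0) (\cite{CD}, Section 4.4). This is known when $|T|\leq2$ (\cite{CD}), in type $A_3$ (\cite{Cha04}) and in type $B_3$ (\cite{GH}).

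We call $\Gamma$ \textbf{admissible} if $\mathcal S_T$ is CAT(1) for every irreducible spherical $T$ \emph{that lies in a non-spherical irreducible clique}.

\begin{thmA}
Let $\Gamma$ and $\Gamma'$ be admissible. Then $A_\Gamma\cong A_{\Gamma'}$ if and only if $\Gamma$ and $\Gamma'$ are related by a finite sequence of twists and slides. There is an algorithm that decides whether this is the case.
\end{thmA}

Slides are described in Definition \ref{DefSlide}. A slide reattaches the pieces of $\Gamma$ that surround the link of a vertex whose edges are all labelled $2$. Both moves preserve the number of vertices and the number of edges with each label, so these numbers are isomorphism invariants among admissible graphs.

Admissibility is an empty condition in FC type. Together with the known cases of the conjecture, this gives the following unconditional statement.

\begin{thmB}
Twists and slides solve the isomorphism problem among the graphs in which no non-spherical irreducible clique contains an irreducible spherical subset of rank at least $3$ other than $A_3$ or $B_3$. This class contains all graphs of FC type, and all graphs of dimension at most $3$ with no subset of type $H_3$.
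\end{thmB}

For arbitrary graphs our result is conditional.

\begin{thmC}
Suppose that the Charney--Davis conjecture holds. Then two arbitrary Artin groups are isomorphic if and only if their defining graphs are related by twists and slides, and the isomorphism problem for Artin groups is decidable.
\end{thmC}

\subsection{Strategy.}

We regard an isomorphism as a single group with two Artin generating sets, and we study the \textbf{common} parabolic subgroups, those which are parabolic for both. The first step plays the role of the classification of dihedral subgroups in \cite{Vas}. Call a parabolic subgroup \textbf{semidefinite} if its irreducible factors are spherical or affine.

\begin{thmD}
Consider two admissible Artin generating sets of a group. Every semidefinite parabolic subgroup without cyclic factors for one of them is contained in a common parabolic subgroup that is semidefinite for both.
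\end{thmD}

The proof uses an action of each irreducible Artin group that is neither spherical nor affine on a CAT($-1$) space. Admissibility is used only to construct this action and its affine analogue (Proposition \ref{PropAction}). We combine the action with the observation that spherical Artin groups, and affine ones outside type $\widetilde C_n$, are generated by roots of commuting elements.

Theorem D controls every generator that lies on an edge with label at least $3$. For the other generators, we show that a suitable link is a common parabolic subgroup. Its normaliser then has two free product decompositions, and comparing them produces a slide. At that point the Coxeter groups can be shown to be isomorphic in an angle-compatible way, and Fioravanti's theorem applies.

Several tools are adapted from earlier work. The construction of Section 3.1 modifies Moussong's metric (\cite{Dav}). The induction along fixed geodesics in Section 3.2 follows Godelle (\cite{God07}) and Cumplido, Martin and Vaskou (\cite{CMV}). The exotic automorphisms in type $\widetilde C_n$ are due to Charney and Crisp (\cite{CC}). Slides are modelled on slide moves in graphs of groups (\cite{For}), whose deformation theory was applied to the twist conjecture in \cite{JMS}.

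\medskip
\textbf{Organisation of the paper:} Section 2 collects known facts and defines the moves. Section 3 contains the geometry. We prove Theorem D in Section 4, and we produce the slides in Section 5. Theorems A, B and C are proved in Section 6.

\section{Preliminaries.}

\subsection{Parabolic subgroups.}

Write $A=A_\Gamma$ and $W=W_\Gamma$. Let $\pi:A\to W$ be the projection and $PA$ its kernel. For $T\subseteq S$ we write $A_T$ and $W_T$ for the subgroups generated by $T$. Their conjugates are the \textbf{parabolic subgroups}, of \textbf{rank} $|T|$. The set $T^\perp$ consists of the vertices outside $T$ that commute with all of $T$, and $\lk(s)$ is the set of vertices adjacent to $s$. A vertex is \textbf{light} if all its edges are labelled $2$, and \textbf{heavy} otherwise. Two generators are conjugate exactly when they are joined by a path of odd edges, in which case they lie in the same \textbf{odd class}.

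The maximal irreducible subsets of $T$ are its \textbf{factors}, and a factor is \textbf{cyclic} if it is a single vertex. We reserve the word \emph{component} for connected components of subgraphs of $\Gamma$. An irreducible set is \textbf{affine} if it is of Euclidean type and has at least three elements. It is \textbf{indefinite} if it is neither spherical nor affine. Semidefinite sets are therefore cliques. We use the same words for the corresponding parabolic subgroups. For a spherical $T$, the Garside element is denoted $\Delta_T$.

We use the following results.
\begin{itemize}
\item[(F1)] $A_T$ is the Artin group on $T$, and $A_T\cap A_U=A_{T\cap U}$ (\cite{vdL}). A parabolic subgroup contained in $A_U$ is conjugate within $A_U$ to some $A_V$ with $V\subseteq U$ (\cite{BP}). Proper inclusions of parabolic subgroups thus increase the rank.
\item[(F2)] Arbitrary intersections of parabolic subgroups are parabolic (\cite{OAIb}, Theorem 1.1 and its first corollary). So every subset $H$ lies in a smallest parabolic subgroup $\Pc(H)$, its \textbf{closure}. We call $H$ \textbf{essential} if $\Pc(H)=A$. The normaliser of $H$ normalises $\Pc(H)$. In a product of parabolic subgroups, $\Pc(H)$ is the product of the closures of the projections of $H$.
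\item[(F3)] An irreducible Artin group has trivial centre if it is non-spherical (\cite{JS,OAIa}), and cyclic centre if it is spherical. In the latter case the product of the generators, in any order, is a root of $\Delta_S^2$ (\cite{BS}).
\item[(F4)] $H_1(PA)$ is the permutation module on the reflections of $W$, with $s^2\mapsto s$ (\cite{Dig}). The class of $\Delta_T^2$ is the sum of the reflections of $W_T$, so that $\Pc(\Delta_T^2)=A_T$. There is a homomorphic retraction $PA\to PA\cap A_T$ (\cite{GP}).
\item[(F5)] Isomorphic spherical Artin groups have isomorphic graphs (\cite{Par04}), and so do isomorphic irreducible affine ones (\cite{HNRSV}).
\end{itemize}
We also use standard facts on Coxeter groups (\cite{Dav,Deo}). A generator outside $T$ normalises $W_T$ only if it lies in $T^\perp$. Hence a normal parabolic subgroup of $A$ is a product of factors, and a non-trivial normal subgroup of an irreducible Artin group is essential. If $R$ is irreducible and non-spherical, then $N_W(W_R)=W_R\times W_{R^\perp}$, and $W_R$ is conjugate into $W_U$ only if $R\subseteq U$.

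\subsection{Ribbons, twists and slides.}

A vertex $t\notin T$ is a \textbf{pivot} for $T$ if the factor $J$ of $T\cup t$ containing $t$ is spherical. A pivot is adjacent to every vertex of $T$. Conjugation by $\Delta_J^{\pm1}$ maps $T$ onto a subset $T_1$ of $T\cup t$, and the remaining vertex of $T\cup t$ is a pivot for $T_1$. A \textbf{ribbon} from $T$ to $T'$ is a product of such elements along a sequence of subsets leading from $T$ to $T'$. A pivot commutes with every non-spherical factor of $T$ and with every light vertex of $T$, so ribbons fix these.

Let $J$ be irreducible and spherical, and let $X$ be a union of components of $\Gamma\setminus(J\cup J^\perp)$. Replacing $X$ by $\Delta_JX\Delta_J^{-1}$ gives a new Artin generating set (\cite{BMMN}). This operation and its inverse, on generating sets or on graphs, are called \textbf{twists}. Every clique lies in $X\cup J\cup J^\perp$ or avoids $X$. So a twist does not change the family of parabolic subgroups defined by cliques.

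Now fix $E\subseteq S$. The \textbf{loops} at $E$ are the light vertices $v_1,\dots,v_r$ whose link is exactly $E$. The \textbf{branches} $X_1,\dots,X_k$ are the other components of $\Gamma\setminus E$. Let $O(E)$ be the group of label-preserving permutations of $E$, modulo those induced by the elements $\Delta_J$ for $J$ a spherical factor of $E$. It embeds in $\operatorname{Out}(A_E)$, as one sees in $W_E$. The ribbons from $E$ to itself in the graph $E\cup X_i$ define a subgroup $H_i\leq O(E)$.

\begin{defi}\label{DefSlide}
Suppose that $r\geq1$. Consider the following operations on tuples $(h_1,\dots,h_k;c_1,\dots,c_r)$ of elements of $O(E)$:
\begin{itemize}
\item replace $h_i$ by $gh_i$, where $g\in h_lH_lh_l^{-1}$ or $g=c_l^{\pm1}$ for some $l$;
\item replace $c_j$ by $gc_j$ or $c_jg$, where $g\in h_lH_lh_l^{-1}$ for some $l$, or $g=c_l^{\pm1}$ with $l\neq j$;
\item replace $c_j$ by $c_j^{-1}$.
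\end{itemize}
Assume that they lead from the trivial tuple to $(h_1,\dots,h_k;1,\dots,1)$, and choose a permutation representing each $h_i$. The corresponding \textbf{slide} replaces each edge from $x\in X_i$ to $e\in E$ by an edge from $x$ to $h_i(e)$ with the same label.
\end{defi}

Twists and slides preserve the isomorphism types of cliques, and hence admissibility.

The group $A$ is the fundamental group of a graph of groups in which all edge groups are $A_E$. It has a central vertex with group $A_E$, joined to one vertex with group $A_{E\cup X_i}$ for each branch, and it has one stable letter for each loop. We write $\mathcal T_E$ for its Bass--Serre tree. Let $N_i$ be generated by $A_E$ and the ribbons from $E$ to itself in $E\cup X_i$, and let $N$ be generated by $A_E$, the $N_i$ and the loops. Then
\begin{equation}\label{EqFree}
N/A_E=(N_1/A_E)*\dots*(N_k/A_E)*F(v_1,\dots,v_r),
\end{equation}
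and conjugation defines a homomorphism $\operatorname{hol}:N/A_E\to O(E)$.

\begin{lemma}\label{LemSlide}
Let $\alpha$ be an automorphism of $N/A_E$ that agrees on each $N_i/A_E$ with conjugation by some $\gamma_i$, and that satisfies $\operatorname{hol}\alpha(v_j)=1$. Lift $\gamma_i$ to an element of $N$ that permutes $E$, and lift $\alpha(v_j)$ to an element $v_j''$ that centralises $E$. Then
$$S''=E\cup\bigcup_i\gamma_iX_i\gamma_i^{-1}\cup\{v_1'',\dots,v_r''\}$$
is an Artin generating set of $A$, whose graph is obtained from $\Gamma$ by a slide. Every slide arises in this way.
\end{lemma}

\begin{pf}
Let $\Gamma''$ be obtained by reattaching each $X_i$ through the permutation induced by $\gamma_i$. The set $S''$ defines a homomorphism $A_{\Gamma''}\to A$. The group $A$ is obtained from $N$ by amalgamating each $A_{E\cup X_i}$ along $N_i$, or equivalently each $\gamma_iA_{E\cup X_i}\gamma_i^{-1}$ along $\gamma_iN_i\gamma_i^{-1}$. The group $A_{\Gamma''}$ is obtained in the same way from its subgroup $N''$. Our homomorphism maps the $i$-th piece isomorphically onto $\gamma_iA_{E\cup X_i}\gamma_i^{-1}$. It maps $N''$ isomorphically onto $N$, because it is the identity on $A_E$ and induces $\alpha$ on the quotient. So it is an isomorphism.

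It remains to compare the possible $\alpha$ with Definition \ref{DefSlide}. Record $\operatorname{hol}\circ\alpha$ by the tuple $(\operatorname{hol}\gamma_i;\operatorname{hol}\alpha(v_j))$. Each operation of the definition is the effect of precomposing $\alpha$ with an elementary automorphism of (\ref{EqFree}), which conjugates one factor, multiplies one $v_j$, or inverts one $v_j$. So every slide arises.

Conversely, $\alpha$ descends to $H_1*\dots*H_k*F(v_1,\dots,v_r)$. By the theorem of Fouxe-Rabinovitch (see \cite{Gil}), an automorphism of this group that is a conjugation on each $H_i$ is a product of such elementary automorphisms. This reaches the required tuple, except that $h_i$ may be wrong by an element of $h_iH_ih_i^{-1}$, or by any element of the image of $\operatorname{hol}$ if $H_i$ is trivial. The first operation corrects both errors.
\end{pf}

\section{Negative curvature and its consequences.}

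Throughout this section $\Gamma$ is admissible. Note that admissibility passes to induced subgraphs.

\subsection{An action on a CAT($-1$) space.}

Let $K$ be a complex with subcomplexes $K_t$, called \textbf{mirrors}, and put $\tau(x)=\{t: x\in K_t\}$. We write $\mathcal U(A,K)$ for the quotient of $A\times K$ that identifies $(g,x)$ with $(gh,x)$ for $h\in A_{\tau(x)}$. This space is simply connected if $K$ is simply connected, the mirrors are non-empty and connected, and the mirrors of adjacent vertices meet (see \cite{BH}, II.12).

\begin{prop}\label{PropAction}
Let $S$ be irreducible and non-spherical. Then $A$ acts on a complete CAT(0) polyhedral complex $X=\mathcal U(A,K)$, which is CAT($-1$) if $S$ is indefinite, such that:
\begin{itemize}
\item[(1)] $\tau(x)\neq S$ for all $x\in K$, and every spherical parabolic subgroup fixes a point;
\item[(2)] for some $\delta>0$ and every $x\in X$, the elements moving $x$ by less than $\delta$ lie in one proper parabolic subgroup;
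\item[(3)] every element of positive translation length has an axis.
\end{itemize}
If $S$ is a clique and $s\in S$ is given, we may also require that $A_T$ fixes a point of $K$ whenever $s$ lies in no non-spherical factor of $T$.
\end{prop}

\begin{pf}
If $m_{ab}=\infty$ for some $a,b$, take the Bass--Serre tree of $A_{S\setminus a}*_{A_{S\setminus\{a,b\}}}A_{S\setminus b}$. Assume from now on that $S$ is a clique. Then $\mathcal S_T$ is CAT(1) for all spherical $T$, because it is the join of the complexes of the factors of $T$.

Property (2) will follow once every $\delta$-ball of $K$ misses some mirror $K_t$. Indeed, a geodesic of length less than $\delta$ from $x\in K$ to $gx$ then only visits translates of $K$ by $A_{S\setminus t}$, which gives $g\in A_{S\setminus t}$.

If $S$ is affine, let $K$ be the Euclidean simplex of $W$. The links of $X$ are joins of round spheres with complexes $\mathcal S_T$, so $X$ is CAT(0). Property (2) holds by compactness of $K$, and (3) holds by \cite{Bri}.

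Now let $S$ be indefinite. Let $B$ be the matrix with diagonal entries $1$ and other entries $-\cos(\pi/m_{tu})$. Let $B^\varepsilon$ be obtained by adding $\varepsilon>0$ to the $(s,s)$ entry, and let $\mathcal P$ be the family of subsets on which $B^\varepsilon$ is positive definite. For small $\varepsilon$, a set belongs to $\mathcal P$ exactly when all its factors are spherical, except that the factor containing $s$ may be affine. For $\rho\geq0$ put
$$C_\rho=\{n\in\R^S_{\geq0}:\ \supp n\in\mathcal P,\ (Bn)_t\leq\rho\text{ for all }t\neq s\}.$$
Give the cells of $C_\rho$ the Euclidean metric $B^\varepsilon$, with mirrors $\{(Bn)_t=\rho\}$ for $t\neq s$. Let $U_\rho=\mathcal U(A_{S\setminus s},C_\rho)$. Some cells here and below are unbounded. The fundamental domains are proper metric spaces with finitely many cells, so the link criterion of \cite{BH}, II.5 still applies.

\step{Claim 1:} $U_\rho$ is CAT(0) for $\rho>0$.

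The set $C_\rho$ is star-shaped about $0$. The mirror of $t$ is star-shaped about $\rho e_t$, and any two mirrors meet. So $U_\rho$ is simply connected. The sets in $\mathcal P$ are the simplices of a piecewise spherical complex $L$ whose Gram matrices are the normalised submatrices of $B^\varepsilon$. It is a metric flag complex with edges of length at least $\pi/2$. By Moussong's lemma (\cite{Dav}, Appendix I), $L$ and its links are CAT(1).

Let $n$ have support $J$. Then $\tau(n)\subseteq J\setminus s$, and the mirror of $t\in\tau(n)$ has normal vector $e_t\in\R^J$. Splitting the tangent cone into $\R^J$ and its orthogonal complement, we find that the link at $n$ is the join of $\mathcal S_{\tau(n)}$, a round sphere and $\operatorname{Lk}_L(J)$. This join is CAT(1).

\step{Claim 2:} $U_0$ is CAT(0).

For $T\in\mathcal P$, project $\R^T$ orthogonally onto the convex cone $\{(Bn)_t\leq0,\ t\in T\setminus s\}$. The image of $n\in C_\rho$ is characterised by
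$$n'=n-\sum_{t\in T\setminus s}\lambda_te_t,\qquad\lambda_t\geq0,\qquad(Bn')_t\leq0,\qquad\lambda_t(Bn')_t=0.$$
The matrix $B$ has non-negative inverse on the spherical set $\{t:\lambda_t>0\}$, so $n'\geq0$. The characterisation shows that $n'$ does not depend on the choice of $T\supseteq\supp n$. If $(Bn)_t=\rho>0$ then $\lambda_t>0$, since otherwise $(Bn')_t\geq\rho$. So mirrors go to mirrors, and we obtain a $1$-Lipschitz map $U_\rho\to U_0$ that is the identity on the copy of $C_0$ in each chamber.

Conversely, if $n\in C_0$ lies on the mirror of $t$, then $n+\rho e_t$ lies on the mirror of $t$ in $C_\rho$. Hence a path in $U_0$ through finitely many chambers lifts to a path in $U_\rho$ that is longer by $O(\rho)$. Distances in $U_0$ are therefore limits of distances in $U_\rho$, and the CAT(0) four-point condition passes to the limit.

\step{The space $X$.} Extend $B$ to a form on $\R^S\oplus\R\omega$ by $\langle\omega,\omega\rangle=-1$, $\langle\omega,e_s\rangle=\sqrt\varepsilon$ and $\langle\omega,e_t\rangle=0$ for $t\neq s$. The projections of the $e_t$ to $\omega^\perp$ have Gram matrix $B^\varepsilon$. So $\R^T\oplus\R\omega$ is Lorentzian for $T\in\mathcal P$. Put
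$$K=\{n\in C_0:(Bn)_s\leq\sqrt\varepsilon\},\qquad K_t=\{n\in K:\langle\omega-n,e_t\rangle=0\}.$$
For $n\in K$ we have $\langle\omega-n,\omega-n\rangle\leq-1-\sqrt\varepsilon\,n_s$. Thus the rays through the vectors $\omega-n$ make each cell of $K$ a convex hyperbolic polyhedron.

The support $J$ of a non-zero $n\in K$ is irreducible and contains $s$, because a spherical set carries no positive vector with $Bn\leq0$. The cell of $J$ is compact if $J$ is spherical, and it has one ideal vertex if $J$ is affine. The distance to the point $n=0$ is a proper function on $K$. The set $K$ and the mirrors $K_t$ for $t\neq s$ are star-shaped about $0$, the mirror $K_s$ is star-shaped about $\sqrt\varepsilon e_s$, and any two mirrors meet. So $X=\mathcal U(A,K)$ is complete and simply connected.

The tangent cone of $X$ at $n=0$ is $U_0$. Let $n\neq0$ have support $J$. Then $\tau(n)=\tau_1\sqcup J^\perp$, where $\tau_1\subseteq J$ is spherical. The vector $e_t$ lies in $\R^J\oplus\R\omega$ for $t\in\tau_1$, and is orthogonal to this subspace for $t\in J^\perp$. So the tangent cone at $n$ is the product of the cone on $\mathcal S_{\tau_1}$, a Euclidean space, and a normal cone $Y_J$ that depends only on $J$. Now choose a point of $C_0$ with support $J$ and $(Bn)_t<0$ for all $t\in J\setminus s$, for instance a small perturbation of $(B^\varepsilon_J)^{-1}e_s$. The tangent cone of $U_0$ at that point is $\R^J\times Y_J$. Hence $Y_J$ is CAT(0) by Claim 2. All links of $X$ are CAT(1), so $X$ is CAT($-1$), which gives (3).

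The point $0$ misses $K_s$. A point with non-empty support $J$ misses the mirror of any vertex outside $J\cup J^\perp$, and such a vertex exists. So $\tau(n)\neq S$. Outside a compact set, $K$ is a disjoint union of cusps, each consisting of points with one affine support, and each missing a mirror. This gives (2). Finally, if $s\notin T$ then $A_T$ fixes $0$. If $s$ lies in a spherical factor $J$ of $T$, then $A_T$ fixes $\sqrt\varepsilon B_J^{-1}e_s$.
\end{pf}

\subsection{Normalisers and roots.}

\begin{prop}\label{PropRibbon}
If $gA_Tg^{-1}\subseteq A_U$, then $g=ur$, where $u\in A_U$ and $r$ is a ribbon from $T$ to a subset of $U$.
\end{prop}

\begin{pf}
We use induction on $|S|$. The spherical case is known (\cite{Par97,God03}), and the statement passes to products. So let $S$ be irreducible and non-spherical, and let $U\neq S$.

\step{Case 1: $A_T$ fixes $x\in K$ and $A_U$ fixes $y\in K$.} The geodesic from $x$ to $g^{-1}y$ is fixed by $A_T$. Cut it into segments lying in chambers $g_0K,\dots,g_mK$, where $g_0=1$, $g_m=g^{-1}$, and the first and last segments are single points. The $i$-th segment has pointwise stabiliser $g_iA_{U_i}g_i^{-1}$. Consecutive segments meet, so $g_i^{-1}g_{i+1}\in A_{V_i}$ for some proper subset $V_i\supseteq U_i\cup U_{i+1}$.

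Suppose that $g_i^{-1}=u_ir_i$, with $u_i\in A_{U_i}$ and $r_i$ a ribbon from $T$ to $T_i\subseteq U_i$. Then $g_{i+1}^{-1}g_iu_i\in A_{V_i}$ conjugates $A_{T_i}$ into $A_{U_{i+1}}$. The induction hypothesis for $V_i$ gives the same form for $g_{i+1}^{-1}$. A last application, for $U_m\supseteq U$, concludes.

If $S$ is a clique, choose $s\notin U$ in Proposition \ref{PropAction}. The non-spherical factors of $T$ lie in $U$, so Case 1 applies. Otherwise $X$ is the tree of a pair $a,b$. If $\{a,b\}\not\subseteq T$, then $gA_Tg^{-1}$ fixes a vertex of the subtree $A_UK$. After multiplying $g$ by an element of $A_U$, we may replace $U$ by $U\setminus a$ or $U\setminus b$, and Case 1 applies again.

\step{Case 2: $a,b\in T$.} Let $R$ be the factor of $T$ containing them. By (F1) we may assume that $g$ normalises $A_R$. It is enough to show that $g\in A_R\times A_{R^\perp}$, since we can then apply induction in $R^\perp$.

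Multiplying by an element of this product, we may assume that $g\in PA$. Dividing by the image of $g$ under the retraction of (F4), we may assume that $g$ centralises $PA\cap A_R$. For $t\in R$ it then normalises $\Pc(t^2)=\langle t\rangle$, and so it commutes with $t$. In particular $g$ preserves the edge $K$, which joins the fixed trees of $a$ and $b$. Thus $g\in A_{S\setminus a}$.

For any $t$ we have $A_{S\setminus t}\cap tA_{S\setminus t}t^{-1}=A_{t^\perp}$. Indeed, the left side is a parabolic subgroup containing $A_{t^\perp}$, and its image in $W$ lies in $W_{t^\perp}$. So if $t\in R$ and $g\in A_{S\setminus t}$, then $g\in A_{t^\perp}$, and hence $g\in A_{S\setminus u}$ for every $u$ not commuting with $t$. As $R$ is irreducible, we obtain $g\in A_{R^\perp}$.
\end{pf}

We will often use the following consequence. If $R$ is a non-spherical factor of $T$, or a cyclic factor formed by a light vertex, then
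\begin{equation}\label{EqNorm}
N(A_T)\subseteq N(A_R)=A_R\times A_{R^\perp}.
\end{equation}
So \emph{in an irreducible Artin group, a proper parabolic subgroup normalised by an essential subgroup is spherical and contains no conjugate of a light generator.}

A subgroup is \textbf{root-closed} if it contains $g$ whenever it contains some $g^k$ with $k\neq0$.

\begin{lemma}\label{LemRoot}
Parabolic subgroups are root-closed. In particular $A$ is torsion-free.
\end{lemma}

\begin{pf}
It is enough to show that $g^k$ is essential when $g$ is essential and $S$ is irreducible. The spherical case is in \cite{CGGW}. In the other cases, suppose that $\Pc(g^k)$ is proper. It is normalised by $g$, so it is spherical and fixes a point of $X$. Then $g$ has a bounded orbit and fixes a point, a contradiction.
\end{pf}

\subsection{Rooted subgroups.}

\begin{defi}
A group is \textbf{rooted} if it has a finitely generated abelian subgroup that lies in no proper root-closed subgroup.
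\end{defi}

Finite products and quotients of rooted groups are rooted.

\begin{lemma}\label{LemExamples}
Spherical Artin groups are rooted. So are the irreducible affine Artin groups that are not of type $\widetilde C_n$.
\end{lemma}

\begin{pf}
In the irreducible spherical case, order the generators so that each $J_i=\{t_1,\dots,t_i\}$ is irreducible. The elements $\Delta_{J_i}^2$ commute, and $t_1\cdots t_i$ is a root of $\Delta_{J_i}^2$.

An affine Artin group is generated by the generators $T_i$ of a spherical subgroup and a copy $\{Y^\lambda\}$ of the coroot lattice. They satisfy $T_i^{-1}Y^\lambda T_i^{-1}=Y^{s_i\lambda}$ whenever $\langle\lambda,\alpha_i\rangle=1$ (\cite{vdL}; \cite{Mac}, Chapter 3). Outside type $\widetilde C_n$, such a $\lambda$ exists for every $i$. Then $Y^\lambda T_i^{-1}$ is a square root of $Y^{\lambda+s_i\lambda}$.
\end{pf}

\begin{lemma}\label{LemAxis}
Let $S$ be irreducible and non-spherical.
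\begin{itemize}
\item[(1)] Finitely many commuting elements of translation length $0$ on $X$ lie in a proper parabolic subgroup.
\item[(2)] Let $S$ be indefinite and let $g$ have positive translation length. Let $\mathcal E(g)$ be the stabiliser of its axis, and $P(g)$ the pointwise stabiliser. Then $P(g)$ is a proper parabolic subgroup and $\mathcal E(g)/P(g)\cong\Z$. The group $\mathcal E(g)$ is root-closed, and contains the centraliser of each element of $\mathcal E(g)\setminus P(g)$.
\item[(3)] If $S$ is indefinite, every essential rooted subgroup lies in some $\mathcal E(g)$.
\end{itemize}
\end{lemma}

\begin{pf}
(1) The points that an element moves by at most $\delta/2$ form a non-empty closed convex set, which is invariant under the other elements. Projecting onto an invariant convex set does not increase displacement. So these sets have a common point, and Proposition \ref{PropAction}.(2) applies.

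(2) The group $P(g)$ is parabolic by (F2). An element reversing the axis would have its square in $P(g)$, which contradicts Lemma \ref{LemRoot}. The translations form a discrete group, because they preserve the non-constant projection of the axis to $K$. Axes are unique in a CAT($-1$) space, which gives the statement on centralisers. Together with Lemma \ref{LemRoot}, this shows that $\mathcal E(g)$ is root-closed.

(3) By (1) and (2), the abelian subgroup of the definition lies in a proper parabolic subgroup or in some $\mathcal E(g)$. Both are root-closed.
\end{pf}

\begin{lemma}\label{LemTools}
The following hold in $A$.
\begin{itemize}
\item[(1)] If $H$ is rooted and $y\in H$, every non-spherical factor of $\Pc(y)$ is a factor of $\Pc(H)$.
\item[(2)] Let $H$ be the image of an irreducible spherical Artin group. If the images of the generators have spherical closures, then $\Pc(H)$ is spherical.
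\item[(3)] If $H_1$ and $H_2$ commute and have semidefinite closures, then $\Pc(H_1H_2)$ is semidefinite.
\item[(4)] If $S$ is irreducible and $A=H_1H_2$ for two commuting subgroups, then one of them is central.
\item[(5)] Let $S$ be irreducible and affine, and let $T$ be an irreducible subset with $|T|=|S|-1$. Then $A_T$ is the only subgroup that contains $A_T$ and has non-trivial centre.
\end{itemize}
\end{lemma}

\begin{pf}
In (1), (2) and (3) we project to one factor of the closure. So we may assume that $S$ is irreducible and that the subgroup is essential.

(1) Let $R$ be a non-spherical factor of $\Pc(y)$. We need $R=A$, which is clear if $S$ is affine. Otherwise $H\subseteq\mathcal E(g)$. The group $P=P(g)$ is spherical by (\ref{EqNorm}), so $y\notin P$. By Proposition \ref{PropRibbon}, $y$ commutes with the squared Garside element of $P$. This element therefore lies in the parabolic subgroup $N(R)$, and so does its closure $P$. Every element of $H$ has a power in $\langle y\rangle P\subseteq N(R)$. Hence $H\subseteq N(R)$, and $R=A$.

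(2) Suppose that $S$ is non-spherical, and use the notation of Lemma \ref{LemExamples}. If the image of $\Delta_{J_i}^2$ had an axis, translation along it would define a homomorphism from its centraliser to $\R$. This homomorphism would vanish on the elliptic elements $t_1,\dots,t_i$ but not on $\Delta_{J_i}^2$, which is absurd. So Lemma \ref{LemAxis}.(1) puts all the $\Delta_{J_i}^2$ in a proper parabolic subgroup. That subgroup contains $H$ by Lemma \ref{LemRoot}, a contradiction.

(3) Suppose that $S$ is indefinite. Each $\Pc(H_i)$ is proper and is normalised by $H_1H_2$, so it is spherical. Commuting groups with fixed points in $X$ have a common fixed point, a contradiction.

(4) It is enough to show that one of the two subgroups is abelian, and we may assume that $|S|\geq2$. If $S$ is spherical or affine, then $A/Z(A)$ is acylindrically hyperbolic (\cite{CW,Cal}). One of the commuting normal subgroups then has finite image in it (\cite{Osi}, Section 7). Its commutator subgroup is finite by Schur's theorem, and hence trivial.

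Let $S$ be indefinite. The product of the generators is essential (\cite{Par07}). By Lemma \ref{LemAxis}.(1), one of the two subgroups, say $H_1$, contains an element $g$ of positive translation length. Then $H_2\subseteq\mathcal E(g)$. The normal subgroup $[H_2,H_2]$ lies in $P(g)$, so it is trivial.

(5) The set $T$ has no pivot, so $A_T$ is its own normaliser. A non-trivial central element $z$ of the given subgroup thus lies in $Z(A_T)$, and $\Pc(z)=A_T$. The subgroup normalises $\Pc(z)$, so it equals $A_T$.
\end{pf}

\section{Recognising the semidefinite parabolic subgroups.}

From now on $S$ and $S'$ are two admissible Artin generating sets of one group $A$. Objects defined from $S'$ carry a prime. Every statement has a symmetric version.

\subsection{Stable closures.}

The closures of the derived subgroups $H^{(k)}$ of a subgroup $H$ decrease with $k$. We call their eventual value the \textbf{stable closure} $\Sc(H)$. It is normalised by $N(H)$. It has no cyclic factor, because $H^{(k+1)}\subseteq[\Sc(H),\Sc(H)]$ for large $k$. Moreover $\Sc(\Sc'(H))\supseteq\Sc(H)$. If $P$ is parabolic, then $\Sc(P)$ is the product of its non-cyclic factors, since these are not solvable.

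\begin{prop}\label{PropStable}
If $P'$ is a semidefinite $S'$-parabolic subgroup, then $\Sc(P')$ is semidefinite.
\end{prop}

\begin{pf}
By Lemma \ref{LemTools}.(3) we may assume that $P'$ is irreducible. Suppose that $Q$ is an indefinite factor of $\Sc(P')$. Conjugating $S$, we may assume that $Q$ is standard, with normaliser $Q\times Q^\perp$. By (\ref{EqNorm}), the group $N'=N(P')$ lies in $Q\times Q^\perp$. Write $x\mapsto\bar x$ for the projection to $Q$. All derived subgroups of $\bar P'$ are essential in $Q$. By Lemma \ref{LemAxis}, $P'$ is not rooted.

So $P'$ has type $\widetilde C_n$, and $N'=P'\times P'^\perp$. Let $t_0,\dots,t_n$ be the generators of $P'$, in their order along the Coxeter diagram. Put
$$w=t_{n-1}\cdots t_1t_0t_1\cdots t_{n-1},\qquad y=(wt_n)^{-1}.$$
The map that sends $t_n$ to $y$ and fixes the other generators is an automorphism of $P'$ (compare \cite{CC}). To see this, write $w=t_{n-1}w_1t_{n-1}$. The element $y$ commutes with $t_0,\dots,t_{n-2}$. Its relation with $t_{n-1}$ holds because $t_{n-1}$ commutes with
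$$(w_1t_{n-1}t_n)^2=(w_1t_{n-1}w_1)(t_nt_{n-1}t_n).$$
The inverse map is $t_n\mapsto(t_nw)^{-1}$.

Let $G_0$, $G_1$ and $G_2$ be generated by $t_1,\dots,t_{n-1}$ together with $t_0$, $t_n$ and $y$ respectively. They are Artin groups of type $B_n$. The image of $y$ in $W'$ is a non-trivial translation, so $\Pc'(y)=P'$.

\step{Claim 1:} Each $\Pc(\bar G_i)$ is spherical.

Let $x$ be one of $t_0,\dots,t_n,y$. Then $P'$ is generated by rooted subgroups containing $x$, chosen among the $G_i$, $\langle t_0,t_n\rangle$ and $\langle t_0,y\rangle$. By Lemma \ref{LemTools}.(1), a non-spherical factor of $\Pc(\bar x)$ is normalised by $\bar P'$, so it equals $Q$. But then Lemma \ref{LemAxis} gives $\bar P'\subseteq\mathcal E(\bar x)$, and $[\bar P',\bar P']$ is not essential. So $\Pc(\bar x)$ is spherical, and Lemma \ref{LemTools}.(2) proves the claim.

\step{Claim 2:} $Q\subseteq N'$.

Write $y=\bar y\,y^\perp$. Let $g\in Q\cap N'$, and let $D\subseteq Q$ be a spherical parabolic subgroup containing $g\bar yg^{-1}$. The rooted group $D\times\langle y^\perp\rangle$ contains $gyg^{-1}$, whose $S'$-closure is $P'$. By Lemma \ref{LemTools}.(1) applied to $S'$, we have $D\subseteq N'$.

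Conjugating $S$ within $Q$, we may assume that $\Pc(\bar y)=A_T$ and $\Pc(\bar G_2)=A_J$ with $T\subseteq J$. Let $U$ consist of $J$ and all vertices occurring in ribbons of $Q$ that start at $T$. The previous paragraph gives $A_J\subseteq N'$. Applying it one pivot at a time gives $A_U\subseteq N'$. Now $A_U$ contains $\bar G_2$. It also contains $\bar t_0$, which normalises $A_T$, by Proposition \ref{PropRibbon}. So $A_U$ contains the essential subgroup $\bar P'$, and $A_U=Q$.

\step{Conclusion.} We have $N'=Q\times L=P'\times P'^\perp$, where $L=N'\cap Q^\perp$. Both $Q$ and $P'$ have trivial centre. Lemma \ref{LemTools}.(4), applied in $Q$, shows that $P'^\perp$ projects trivially to $Q$. So $P'^\perp\subseteq L$. Then $Q$ centralises $P'^\perp$, and so it has non-abelian projection to $P'$. The same lemma, applied in $P'$, gives $L\subseteq P'^\perp$. Hence the projection identifies $P'$ with $Q$.

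By Claim 1 and Lemma \ref{LemTools}.(5), the three groups $G_i$ are parabolic subgroups of $Q$. Their images in $H_1(Q)\cong\Z^3$ are therefore coordinate subspaces for the basis given by the odd classes of $Q$. But these images are the planes $\langle t_1,t_0\rangle$, $\langle t_1,t_n\rangle$ and $\langle t_1,t_0+t_n\rangle$. Three distinct coordinate planes of $\Z^3$ have no line in common, a contradiction.
\end{pf}

\subsection{Common parabolic subgroups.}

\begin{lemma}\label{LemMatch}
Let $M$ be a common parabolic subgroup with centre $Z$. There is a bijection $M_i\leftrightarrow M_i'$ between its non-cyclic factors for $S$ and for $S'$ such that $M_iZ=M_i'Z$. We have $[M_i,M_i]=[M_i',M_i']$ and $\Sc'(M_i)=M_i'$. If one of $M_i$ and $M_i'$ is semidefinite, then they have the same diagram. The product of all the semidefinite factors of $M$ is a common parabolic subgroup.
\end{lemma}

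\begin{pf}
A non-cyclic factor $M_j'$ is generated by the commuting projections of the $S$-factors. By Lemma \ref{LemTools}.(4), exactly one of these projections is non-central. So the decomposition of $M/Z$ given by $S'$ refines the one given by $S$, and by symmetry they agree. This proves the first two sentences.

By Proposition \ref{PropStable}, $M_i$ is semidefinite if and only if $M_i'$ is. The group $M_iZ/Z$ has torsion in the spherical case and none in the affine case. In the affine case $M_i\cong M_i'$. In the spherical case $M_i\times\Z^a\cong M_i'\times\Z^b$ for some $a,b$. So (F5) applies. The last statement holds because $Z$ lies in the product of the semidefinite factors.
\end{pf}

\begin{thm}[Theorem D]\label{ThmD}
Let $T\subseteq S$ be maximal among the semidefinite subsets without cyclic factors. Then $T$, together with the cyclic factors of $T^\perp$, generates a common semidefinite parabolic subgroup.
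\end{thm}

\begin{pf}
By maximality, every pivot for $T$ lies in $T^\perp$. Proposition \ref{PropRibbon} then shows that $N(A_T)=A_T\times A_{T^\perp}$, and that $A_T$ is maximal among all semidefinite parabolic subgroups without cyclic factors.

By Proposition \ref{PropStable}, $\Sc'(A_T)$ lies in a maximal $S'$-parabolic subgroup $P'$ of this kind. The group $\Sc(P')$ is semidefinite and contains $A_T$, so it equals $A_T$. It follows that $\Sc'(A_T)\supseteq P'$, with equality. Hence $N(A_T)=N(P')$, and this group is a common parabolic subgroup. The product of its semidefinite factors is the subgroup in the statement, and Lemma \ref{LemMatch} applies.
\end{pf}

By (F2), every subset of $A$ lies in a smallest common parabolic subgroup, which is normalised by the normaliser of the subset. We write $M_s$ for the one containing a generator $s$. We call $s$ \textbf{rigid} if $M_s=\langle s\rangle$, \textbf{tame} if $M_s$ is semidefinite, and \textbf{wild} otherwise. A rigid generator is conjugate to an element of $S'$ or to its inverse. By Theorem \ref{ThmD}, \emph{heavy generators are tame}.

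\begin{lemma}\label{LemMs}
For $s\in S$ we have $M_s=A_{U(s)}$ for some $U(s)\subseteq S$. Let $t\in\lk(s)\setminus U(s)$. If $m_{st}=2$, then $t\in U(s)^\perp$. If $m_{st}\geq3$, then $U(s)\setminus s$ commutes with both $s$ and $t$.
\end{lemma}

\begin{pf}
Suppose first that $M_s=A_U$ is standard. If $m_{st}=2$, then $t$ normalises $A_U$, so $t\in U^\perp$. If $m_{st}\geq3$, then $\Delta=\Delta_{\{s,t\}}$ is such that $\Delta^2$ normalises $A_U$. For $u\in U\setminus s$, the commutator of $u$ and $\Delta^2$ lies in $PA\cap A_U$. By (F4), $u$ permutes the reflections of $W_{\{s,t\}}$ other than $s$. These reflections generate $W_{\{s,t\}}$, so $u$ commutes with $s$ and $t$.

By (F1), every odd class contains a generator $s$ for which $M_s$ is standard. If $m_{st}$ is odd, then $M_t=\Delta M_s\Delta^{-1}$. This group is $A_U$ if $t\in U$, and $A_{(U\setminus s)\cup t}$ otherwise. So the property spreads to the whole class.
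\end{pf}

\section{Removing the wild generators.}

\subsection{Finding a common link.}

\begin{prop}\label{PropLink}
If $S$ or $S'$ contains a wild generator, then there is a wild $v\in S$ such that $A_{\lk(v)}$ is a common parabolic subgroup.
\end{prop}

\begin{pf}
Let $M$ be minimal among the conjugates of the groups $M_u$, where $u\in S\cup S'$ is wild. After conjugating $S$ and $S'$, we may assume that $M$ is standard for both and that $M=M_u$. By Lemma \ref{LemMatch}, the factor of $M$ containing $u$ is indefinite. Let $A_{S_1}$ and $A'_{S_1'}$ be this factor and its match. Each is the stable closure of the other, so they have the same normaliser
$$N=A_{S_1}\times A_{S_1^\perp}=A'_{S_1'}\times A'_{S_1'^\perp}.$$
By Lemma \ref{LemMatch}, the two second factors are equal. Let $G$ be the quotient of $N$ by this subgroup. It is irreducible,and it has the two Artin generating sets $S_1$ and $S_1'$. Its common parabolic subgroups correspond to those of $N$ that contain $A_{S_1^\perp}$.

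Call $s\in S_1$ \textbf{top} if $M_s=M$. A top generator is wild, hence light, and it lies in no proper common parabolic subgroup of $G$. By minimality of $M$, the other generators are tame, both in $A$ and in $G$. The same holds for $S_1'$. Let $\chi$ be the abelianisation of the quotient of $G$ by all its proper common parabolic subgroups. For either generating set, $\chi$ kills the non-top generators and maps the top ones to a basis of a free abelian group. In particular there is a top $v\in S_1$. Put $L=\lk(v)\cap S_1$. Until the last paragraph we work in $G$.

\step{Claim 1:} $L$ is semidefinite and $\chi(A_L)=0$.

Let $\mathcal J$ be the family of conjugates of the subgroups $A_X\times A_Y$, where $X$ and $Y$ are disjoint and commute, $\chi(A_Y)\neq0$, and either $\chi(A_X)\neq0$ or $X$ is not semidefinite. We show that $D=\Pc'(A_X\times A_Y)$ belongs to $\mathcal J'$. It then follows, by iteration, that each member of $\mathcal J$ lies in a reducible common parabolic subgroup, which is proper. This cannot happen for $A_L\times\langle v\rangle$, so the claim will follow.

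Choose a factor $Q$ of $D$ such that $\chi$ is non-zero on the projection of $A_Y$ to $Q$. If $D\notin\mathcal J'$, the other factors of $D$ are semidefinite and are killed by $\chi$. Let $\bar X$ and $\bar Y$ be the projections of $A_X$ and $A_Y$ to $Q$. Some $g\in\bar Y$ has non-zero exponent sum in some top generator $w$ of $Q$. So $g$ is hyperbolic in the Bass--Serre tree of the HNN splitting of $Q$ with stable letter $w$. The group $\bar X$ commutes with $g$ and translates along its axis.

The kernel of this action of $\bar X$ lies in a proper parabolic subgroup of $Q$, and is normalised by the essential subgroup $\bar X\bar Y$. By (\ref{EqNorm}), its closure is spherical and is killed by $\chi$. Hence $\Sc'(A_X)$ is semidefinite. By Proposition \ref{PropStable}, so is $X$. Therefore $\chi(A_X)\neq0$, and $\bar X$ translates non-trivially. Now all of $\bar X\bar Y$ translates along the axis, and $\chi$ kills the kernel for the same reason. So $\chi(A_X\times A_Y)$ is cyclic. But it has rank at least $2$, a contradiction.

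\step{Claim 2:} $A_L$ lies in a proper common parabolic subgroup.

Let $P$ be a semidefinite $S_1$-parabolic subgroup with $\chi(P)=0$. Each factor of $P$ has semidefinite $S_1'$-closure. For non-cyclic factors this is Theorem \ref{ThmD}, and for cyclic ones it is tameness. By Lemma \ref{LemTools}.(3), $\Pc'(P)$ is semidefinite. A top generator in it would form a cyclic factor to which $P$ projects non-trivially. So $\chi(\Pc'(P))=0$. Starting from $A_L$ and taking closures alternately for the two generating sets, we reach a common semidefinite parabolic subgroup. This proves the claim.

\smallskip
Let $D$ be the smallest common parabolic subgroup containing $A_L$. It is proper, so it is conjugate into $A_{S_1\setminus v}$. Thus it is elliptic in the tree of the HNN splitting with stable letter $v$. Since $v$ normalises $D$, the group $D$ fixes the axis of $v$ pointwise. Hence $D=A_L$. Finally, Lemma \ref{LemMs} gives $\lk(v)=L\cup S_1^\perp$. So $A_{\lk(v)}$ is the preimage of $D$ in $N$, and it is a common parabolic subgroup of $A$.
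\end{pf}

\subsection{Comparing two splittings.}

Call $E\subseteq S$ \textbf{gathered} if, for every $F\neq E$ joined to $E$ by a ribbon, all the pivots for $F$ lie in one component of $\Gamma\setminus F$.

\begin{lemma}\label{LemGather}
Any subset $E$ can be made gathered by twists that do not change $E$ or its loops.
\end{lemma}

\begin{pf}
Suppose that $F$ violates the definition. Choose a shortest sequence $F=F_0,\dots,F_m=E$ in which $F_{i+1}\subseteq F_i\cup t_i$ is obtained from a pivot $t_i$, with spherical factor $J_i$. The vertices of $F_i\setminus F$ lie in spherical factors of $F_i$, so they are adjacent to all other vertices of $F_i\cup t_i$. Hence the sets $(F_i\cup t_i)\setminus F$ are connected, and consecutive ones meet. They all lie in one component of $\Gamma\setminus F$, which also contains the loops at $E$.

Let $X$ be another component that contains a pivot for $F$. Conjugate $X$ successively by $\Delta_{J_0},\dots,\Delta_{J_{m-1}}$. Before the $i$-th step, the neighbours of $X$ lie in $F_i\subseteq J_i\cup J_i^\perp$. No vertex of $X$ is adjacent to $t_i$, so $X$ avoids $J_i\cup J_i^\perp$. Each step is therefore a twist. At the end $X$ is a component of $\Gamma\setminus E$, whereas at the start it was adjacent to $F\setminus E$. The graph $\Gamma\setminus X$ is unchanged. So the number of components of $\Gamma\setminus E$ has increased, and the process terminates.
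\end{pf}

\begin{lemma}\label{LemElliptic}
Suppose that $A_E=A'_{E'}$ and that $E$ is gathered. Then each of the groups $N_i$ of (\ref{EqFree}) is elliptic in the tree $\mathcal T'_{E'}$.
\end{lemma}

\begin{pf}
The edge stabilisers of this tree are the conjugates of $A_E$. Let $J\subseteq S$ be irreducible and spherical, with $|J|\geq2$. By Theorem \ref{ThmD}, $A_J$ lies in an $S'$-parabolic subgroup defined by a clique. Either this subgroup is elliptic, or it is conjugate into $A_E\times\langle v'\rangle$ for a loop $v'$. In the second case $A_J=\Sc(A_J)$ is conjugate into $A_E$. So $A_J$ is always elliptic.

It follows that a hyperbolic generator $t\in S$ is light. If it had a hyperbolic neighbour $u$, some $t^au^b$ with $ab\neq0$ would fix their common axis. Its closure $\langle t,u\rangle$ would then be elliptic, which is absurd. So $A_{\lk(t)}$ fixes the axis of $t$ pointwise. For $t\in S$, let $C_t$ be the fixed tree or the axis of $t$. Then $C_t$ meets $C_u$ whenever $t$ and $u$ are adjacent.

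Let $F$ be joined to $E$ by a ribbon, so that $A_F$ is an edge stabiliser. Let $t$ be a pivot for $F$. If $t$ is hyperbolic, then $\lk(t)=F$ by comparison of ranks, and $t$ is an isolated vertex of $\Gamma\setminus F$. If $t$ is elliptic, then $A_{F\cup t}$ is a product of two commuting elliptic subgroups. It therefore fixes a vertex $p(F,t)$, which is unique by comparison of ranks.

\step{Claim:} If $t$ and $u$ are elliptic pivots in one component of $\Gamma\setminus F$, then $p(F,t)=p(F,u)$.

Otherwise, choose an edge $e$ between these two vertices. Its stabiliser is $A_F$. Along a path from $t$ to $u$ in $\Gamma\setminus F$, some $C_x$ contains $e$. Since $x\notin A_F$, the generator $x$ is hyperbolic and $\lk(x)\subseteq F$. Then $x$ is isolated in $\Gamma\setminus F$, so $x=t$, a contradiction. This proves the claim.

\smallskip
If $F\neq E$, then $F$ has a heavy pivot, and all its pivots lie in one component. So they are all elliptic, and they define a single vertex $p(F)$. The pivots for $E$ that lie in the branch $X_i$ are not loops. So they are elliptic too, and if there are any, they define a single vertex $p(E)$. A step of a ribbon in $E\cup X_i$, from $F$ to $F_1$, lies in a group $A_{F\cup t}=A_{F_1\cup t_1}$, which fixes $p(F)=p(F_1)$. Hence all these vertices coincide, and $N_i$ fixes this vertex.
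\end{pf}

\begin{prop}\label{PropTame}
After applying twists and slides to $S$, and twists to $S'$, all generators in $S$ and $S'$ are tame.
\end{prop}

\begin{pf}
Twists do not affect tameness, since they preserve the semidefinite parabolic subgroups. Suppose that some generator is wild, and take $v$ as in Proposition \ref{PropLink}. Put $E=\lk(v)$, and conjugate $S'$ so that $A_E=A'_{E'}$. By Lemma \ref{LemGather} we may assume that $E$ and $E'$ are gathered.

The edges of $\mathcal T_E$ fixed by $A_E$ have stabiliser exactly $A_E$. So they are the translates of the fundamental edges by the normaliser of $A_E$. With Proposition \ref{PropRibbon}, this shows that the group $N$ in (\ref{EqFree}) is the full normaliser of $A_E$. The same holds for $S'$, and we get two free product decompositions of $N/A_E$.

By Lemma \ref{LemElliptic} and its symmetric version, each non-trivial $N_i/A_E$ is conjugate into some $N_l'/A_E$, and conversely. Free factors are malnormal, so these groups match up to conjugacy. Killing them shows that $E$ and $E'$ have the same number of loops. Hence some automorphism $\alpha$ of $N/A_E$ is a conjugation on each $N_i/A_E$ and sends the loops at $E$ to the loops at $E'$. The latter centralise $A_E$. By Lemma \ref{LemSlide}, a slide produces a generating set $S''$ in which the loops at $E$ have been replaced by elements of $S'$. These elements are rigid.

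It remains to check that every other tame light generator $w$ stays tame. If $w\in E$, then $M_w\subseteq A_E$ is unchanged. If $w\in X_i$, the clique $U(w)$ lies in $E\cup X_i$, and $\gamma_iM_w\gamma_i^{-1}$ is an $S''$-parabolic subgroup. So the number of wild generators in $S$ has decreased. When it reaches zero, $S'$ has no wild generator either, by Proposition \ref{PropLink}.
\end{pf}

\section{The isomorphism problem.}

In Sections 6.1 and 6.2 we assume that all generators in $S$ and $S'$ are tame. We write $\pi':A\to W'$ for the Coxeter quotient defined by $S'$.

\subsection{Non-rigid generators.}

\begin{lemma}\label{LemTransvect}
After changing $S$ and $S'$ by automorphisms of $A$, we may assume that no heavy non-rigid generator $s$ is a cyclic factor of $M_s$.
\end{lemma}

\begin{pf}
Suppose that $s\in S$ is such a generator, and choose $t$ with $3\leq m_{st}<\infty$. By Lemma \ref{LemMs}, the group $D=A_{U(s)\setminus s}$ equals $M_s\cap tM_st^{-1}$, so it is a common parabolic subgroup. It is normal in $M_s$ with quotient $\Z$. Hence $M_s=D\times\langle s'\rangle$, where $s'$ is conjugate into $S'$, and $s=s'^{\pm1}g$ with $g\in Z(D)$.

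For each $u$ in the odd class of $s$ we have $M_u=D\times\langle u\rangle$. By Lemma \ref{LemMs}, $g$ commutes with $u$ and with all its neighbours. Multiplying this whole class by $g^{-1}$ therefore defines an automorphism. It preserves every standard common parabolic subgroup, and it makes $s$ rigid. So tameness is preserved and the number of rigid generators increases.
\end{pf}

Let $s\in S$ be non-rigid. If $s$ is light, it is a cyclic factor of $U(s)$. If $s$ is heavy, the factor $I(s)$ of $U(s)$ containing it is now non-cyclic, and we call $I(s)$ a \textbf{block}. In both cases Lemma \ref{LemMs} gives
\begin{equation}\label{EqStar}
\lk(s)\subseteq U(s)\cup U(s)^\perp.
\end{equation}
So each neighbour of a heavy non-rigid $s$ lies in $I(s)$ or commutes with $I(s)$. Hence $I(s)$ is the only non-cyclic factor that contains $s$ in a semidefinite common parabolic subgroup $A_U$. In particular all non-rigid vertices of a block have the same block.

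Let $I=I(s)$ be a block, and let $I'$ be the factor of $M_s$ matched with $A_I$ by Lemma \ref{LemMatch}. The rigid generators in $I$ are non-central in $M_s$, so they lie in $I'$.

\begin{lemma}\label{LemBlock}
There is an isomorphism $W_I\to\pi'(I')$ that maps $I$ onto a conjugate of a subset of $S'$, and that agrees with $\pi'$ on the rigid generators of $I$.
\end{lemma}

\begin{pf}
We may assume that $I'$ is standard. The diagrams of $A_I$ and $I'$ are isomorphic. The projection $p:A_I\to I'$ fixes the rigid generators and is an isomorphism modulo centres. The set $I_0$ of rigid generators is a proper union of odd classes of $I$, and we may assume that it is non-empty. So $I$ has type $I_2(2m)$, $B_n$, $F_4$, $\widetilde B_n$, $\widetilde C_n$, $\widetilde F_4$ or $\widetilde G_2$.

Each rigid class $K$ lies, up to conjugation and inversion, in a class $K'$ of $I'$. Distinct classes give distinct classes. Killing the centre and $K$ in $A_I$ gives the same group as killing the centre and $K'$ in $I'$. In each of our diagrams these quotients distinguish the classes up to symmetry. For $B_n$ with $n\geq3$, and for $\widetilde B_n$, $\widetilde C_n$ and $\widetilde G_2$, the quotient is abelian for exactly one class. For $\widetilde F_4$ the two quotients have types $A_2$ and $A_3$. So the assignment $K\mapsto K'$ is induced by a diagram isomorphism.

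This proves the lemma if $I_0$ is a single vertex. It also does so if $I_0$ consists of the two ends of $\widetilde C_n$, because all commuting pairs of reflections from these two classes are conjugate. Two cases remain.

\step{Case 1: $I_0$ is a class of type $A_k$ with $k\geq2$, and $I$ is not of type $\widetilde B_3$.} Each vertex of $I\setminus I_0$ commutes with all of $I_0$, except possibly one end. Let $f:A_I\to\mathfrak S_{k+1}$ be $\pi'p$ followed by the retraction that kills the classes other than $I_0'$. It is onto, and it sends $I_0$ to transpositions.

Suppose that $f$ is not injective on $I_0$. The braid relations then show that $f$ is constant on $I_0$, or that $k=3$ and the two ends have the same image. In both cases $f(I\setminus I_0)$ centralises $f(I_0)$. So fewer than $k$ transpositions generate a non-trivial normal subgroup of $\mathfrak S_{k+1}$, which is impossible.

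Hence $f(I_0)$ is a simple system of $\mathfrak S_{k+1}$, and $\pi'(I_0)$ generates a copy of $\mathfrak S_{k+1}$. The parabolic closure of this finite reflection group has rank at most $k$, and it maps onto $\mathfrak S_{k+1}$ under the retraction. It is therefore conjugate to $W'_{I_0'}$. So $\pi'(I_0)$ is conjugate to $I_0'$, in either of its two orders.

\step{Case 2: $I_0$ has type $D_n$ in $\widetilde B_n$, with $D_3=A_3$, or type $B_n$ in $\widetilde C_n$.} Here $p$ is an isomorphism. By parts (2) and (5) of Lemma \ref{LemTools}, $A_{I_0}$ is a parabolic subgroup of $I'$, and it has the same type by (F5). So $\pi'(I_0)$ is a Coxeter generating set, made of reflections, of a parabolic subgroup of that type. The diagram is a tree with labels at most $4$, so $\pi'(I_0)$ is conjugate to $I_0'$. The resulting bijection $I_0\to I_0'$ respects classes. It extends to a diagram isomorphism, unless it is twisted by a triality of $D_4$.

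To exclude this, realise $W(\widetilde B_4)$ with walls $x_i\pm x_j\in\Z$ and $x_i\in\frac12+\Z$, so that $W(D_4)$ fixes the origin. The elements that move the origin to a point with even coordinate sum form a subgroup of index $2$. Let $u$ be the vertex of $I\setminus I_0$. Under a triality, $\pi'p(u)$ would centralise a subgroup of type $A_3$ whose fixed line is $\R(1,1,1,\pm1)$. It would preserve this line, and so it would lie in the subgroup of index $2$. This contradicts the surjectivity of $\pi'p$.
\end{pf}

\begin{lemma}\label{LemCount}
Let $M$ be a common parabolic subgroup. The number of cyclic factors $c$ of $M$ with $M_c=M$ is the same for $S$ and for $S'$.
\end{lemma}

\begin{pf}
The total number of cyclic factors is the same, by Lemma \ref{LemMatch} and the rank of the centre. For a cyclic factor $c$, the group $M_c$ is normal in $M$, so it is a product of factors for both generating sets. Hence the total number is the sum of the numbers in the statement, taken over all normal common parabolic subgroups of $M$. We conclude by induction on the rank.
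\end{pf}

\subsection{Passing to the Coxeter groups.}

\begin{prop}\label{PropTwist}
If all generators are tame, the graphs of $S$ and $S'$ are related by twists.
\end{prop}

\begin{pf}
We assume the conclusion of Lemma \ref{LemTransvect}, and define a map $r$ from $S$ to the reflections of $W'$. For a rigid $s$, put $r(s)=\pi'(s)$. On each block, use Lemma \ref{LemBlock}. The light non-rigid generators $c$ with a given group $M_c=M$ are cyclic factors of $M$. Using Lemma \ref{LemCount}, match them with the cyclic $S'$-factors $c'$ of $M$ that satisfy $M_{c'}=M$, and put $r(c)=\pi'(c')$.

\step{Claim 1:} $r$ defines a homomorphism $W\to W'$.

The relation between $s$ and $t$ holds if both are rigid, or if they lie in a common block. In the remaining case $s$ is non-rigid, say, and $m_{st}=2$. We have $r(s)\in\pi'(D_s)$, where $D_s=Z(M_s)$ if $s$ is light and $D_s=A_{I(s)}Z(M_s)$ if $s$ is heavy. Also $r(t)\in\pi'(M_t)$.

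Either $s$ belongs to the clique $U(t)$, or it commutes with $U(t)$. In both cases (\ref{EqStar}) gives $U(t)\subseteq U(s)\cup U(s)^\perp$. So $M_t$ centralises $Z(M_s)$. This settles the case where $s$ is light, and by symmetry the case where $t$ is light and non-rigid.

Let $s$ be heavy. Then $t$ commutes with $I(s)$, which settles the case where $t$ is rigid. If $t$ is heavy and non-rigid, then $I(t)$ commutes with $s$. It is irreducible and contains $t\notin I(s)$, so it is disjoint from $I(s)$ and commutes with it. Since $M_s$ also centralises $Z(M_t)$, the groups $D_s$ and $D_t$ commute.

\step{Claim 2:} $r$ is an isomorphism.

We show that $r(U(s))$ generates $\pi'(M_s)$ for each $s$. By construction, $r$ maps the cyclic $S$-factors of $M_s$ onto the images of its cyclic $S'$-factors. Let $I$ be a non-cyclic factor, matched with $I'$. If $I$ contains a non-rigid generator, then it is a block, and $r(I)$ generates $\pi'(I')$.

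Otherwise $A_I\subseteq I'$. These two groups have the same commutator subgroup and the same diagram. The induced injection between their abelianisations sends basis vectors to basis vectors, up to sign. So $A_I=I'$, and again $r(I)$ generates $\pi'(I')$.

Hence $r$ is onto. By symmetry there is a surjection $W'\to W$. Finitely generated linear groups are Hopfian, so $r$ is an isomorphism.

\step{Claim 3:} If $m=m_{st}<\infty$, then $\{r(s),r(t)\}$ is conjugate to a subset of $S'$.

The Coxeter generating sets $r(S)$ and $S'$ have the same reflections (\cite{BMMN}, Section 3). So they have the same finite parabolic subgroups of rank $2$, as these are the maximal finite subgroups generated by two distinct reflections. This proves the claim for $m\in\{2,3,4,6\}$, because for these values any two reflections that generate the dihedral group form a simple system. The claim also holds when $s$ and $t$ lie in a block.

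So let $s$ and $t$ be rigid, with $m=5$ or $m\geq7$. By Theorem \ref{ThmD} they lie in a factor $I$ of a common parabolic subgroup, of type $I_2(m)$, $H_3$ or $H_4$. All vertices of $I$ are conjugate to $s$ or $t$, so they are rigid, and $A_I=I'$ as above. Let $h$ be the Coxeter number, and let $c$ and $c'$ be the products of the generators in the two generating sets of $A_I$. Comparing centres gives $c^h=c'^{\pm h}$. All $h$-th roots of the squared Garside element are conjugate (\cite{Bes}, Theorem 12.4). So $\pi'(c)$ is a Coxeter element of $\pi'(I')$.

In type $I_2(m)$ this is the claim. In types $H_3$ and $H_4$, choose roots for the reflections in $r(I)$ with non-positive inner products. Their Gram matrix is either the standard one, or has $\cos(2\pi/5)$ in place of $\cos(\pi/5)$. In the second case, the characteristic polynomial of $\pi'(c)$ would be the Galois conjugate of that of a Coxeter element, and these polynomials are different. So $r(I)$ is a simple system, and the claim follows.

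\smallskip
We have shown that $r(S)$ and $S'$ are angle-compatible Coxeter generating sets of $W'$. By Fioravanti's theorem (\cite{Fio}), two such sets differ, up to conjugation, by a finite sequence of elementary twists. These act on labelled graphs exactly as the twists of Section 2.2.
\end{pf}

\subsection{Proofs of the main theorems.}

\begin{pf}[Proof of Theorem A]
Twists and slides preserve the isomorphism type of the group, by \cite{BMMN} and Lemma \ref{LemSlide}. Conversely, an isomorphism $A_\Gamma\cong A_{\Gamma'}$ gives one group with two admissible generating sets. By Proposition \ref{PropTame}, twists and slides make all generators tame. By Proposition \ref{PropTwist}, the resulting graphs are related by twists.

Both moves preserve the number of vertices and the multiset of labels, and only finitely many graphs share these data. For each such graph we can list all twists. We can also list all slides, since the groups $H_i$ and the set of tuples reached in Definition \ref{DefSlide} are found by finite searches. It remains to check whether $\Gamma$ and $\Gamma'$ are connected in the resulting finite graph of moves.
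\end{pf}

\begin{pf}[Proof of Theorems B and C]
The graphs in Theorem B are admissible by \cite{CD,Cha04,GH}. If the Charney--Davis conjecture holds, every graph is admissible. Both theorems therefore follow from Theorem A.
\end{pf}

\end{document}
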